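\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3.3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{The Baum--Connes conjecture in asymptotic dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

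\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for all countable groups of asymptotic dimension one. The main step is to show that a finitely generated group of asymptotic dimension one is a direct limit of groups acting properly on CAT(0) cube complexes of bounded degree. We also show that a non-compact totally disconnected locally compact group with property (T), for instance an infinite discrete Kazhdan group, has asymptotic dimension at least two. Similar results are obtained for groups of rational homological dimension one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Groups of asymptotic dimension one}

Asymptotic dimension was introduced by Gromov as a large scale counterpart of covering dimension \cite{Gro}. A finitely presented group of asymptotic dimension one is virtually free \cite{FW,Gen}. Without finite presentability the class is much richer. It contains all infinite finitely generated (locally finite)-by-free groups, some of which fail the Haagerup property \cite{CI}. Le Boudec showed that it also contains finitely generated simple groups, and that there are non-discrete compactly generated simple groups of asymptotic dimension one \cite{LB}.

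These examples are built from an action on a tree, and their dimension is computed from that action. In this paper we go in the opposite direction, and ask what follows from the dimension alone. The difficulty is that the covers witnessing the dimension depend on a scale and are not invariant under the group.

\subsection{The Baum--Connes conjecture}

Given a countable group $G$ and a separable $G$-$C^*$-algebra $B$, we have the reduced and maximal assembly maps
\[ \mu_r : K^{\mathrm{top}}_*(G;B) \to K_*(B \rtimes_r G), \qquad \mu_m : K^{\mathrm{top}}_*(G;B) \to K_*(B \rtimes_m G). \]
The group $G$ satisfies the \textit{Baum--Connes conjecture with coefficients} if $\mu_r$ is bijective for every $B$ \cite{BCH}. We refer to \cite{Val} for a recent account. The conjecture holds for groups with the Haagerup property \cite{HK} and for hyperbolic groups \cite{Laf}. It fails in general \cite{HLS}, and counterexamples with $B=\C$ have recently been announced \cite{OAI}.

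Yu proved the Novikov conjecture for groups of finite asymptotic dimension with a finite classifying space \cite{Yu}, and by \cite{HR,Hig} the map $\mu_r$ is injective for every finitely generated group of finite asymptotic dimension. These arguments say nothing about surjectivity. To our knowledge, it was open whether surjectivity follows from a bound on the asymptotic dimension even when the bound is one. We settle this case.

\begin{thm} \label{thm-BC}
Let $G$ be a countable group of asymptotic dimension at most one. Then $\mu_r$ and $\mu_m$ are bijective for every separable $G$-$C^*$-algebra $B$. In particular $G$ satisfies the Baum--Connes conjecture with coefficients, and $K_*(B \rtimes_m G) \to K_*(B \rtimes_r G)$ is an isomorphism.
\end{thm}

For groups acting on a tree with locally finite stabilizers, such as the discrete examples above, the conjecture was known by a theorem of Oyono-Oyono \cite{Oyo}. In Theorem \ref{thm-BC} no action is given, and the assumption is invariant under coarse equivalence.

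\subsection{Approximation by cubulated groups}

Theorem \ref{thm-BC} rests on the following structure result. A cube complex has \textit{bounded degree} if the number of edges at a vertex is uniformly bounded. Such a complex is locally finite and finite dimensional.

\begin{thm} \label{thm-limit}
Let $G$ be a finitely generated group of asymptotic dimension one. Then $G$ is the direct limit of a sequence of surjections $G_1 \to G_2 \to \cdots$ of finitely generated groups, each of which acts properly on a CAT(0) cube complex of bounded degree.
\end{thm}

The limit cannot be dispensed with. Indeed $G$ itself may have no proper action on any CAT(0) cube complex, and when it has one the complex may have to be infinite dimensional (see Subsection \ref{subsec-final}).

Here is the idea of the proof. At a given scale, the dimension assumption breaks every cut of the Cayley graph into pieces of bounded size, each of which is a cocycle as far as short loops can see. We restore invariance by taking all the translates of all the pieces. These cross each other, so we record the pieces met by a path in a right-angled Artin group rather than in a free group. The main point is that this record is proper (Proposition \ref{prop-key}).

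\subsection{Property (T)}

The construction does not require the group to be discrete, and it has the following consequence.

\begin{thm} \label{thm-T}
A non-compact totally disconnected locally compact group with Kazhdan's property (T) has asymptotic dimension at least two. In particular this holds for every infinite discrete group with property (T).
\end{thm}

For finitely presented groups this follows from \cite{FW,Gen}. The bound is attained by cocompact lattices in $\mathrm{SL}_3(\Q_p)$. These lattices also show that Theorem \ref{thm-limit}, and the assertion about $\mu_m$ in Theorem \ref{thm-BC}, fail in dimension two. We prove nothing about $\mu_r$ in dimension two or more.

\subsection{Homological dimension one}

Dunwoody proved that a finitely generated group of rational cohomological dimension one is virtually free \cite{Dun}. Our method applies under the weaker assumption that the rational \textit{homological} dimension $\hd_\Q(G)$ is at most one.

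\begin{thm} \label{thm-hd}
Let $G$ be an infinite finitely generated group with $\hd_\Q(G) \leq 1$. Then:
\begin{enumerate}[label=(\alph*)]
\item the conclusion of Theorem \ref{thm-limit} holds for $G$;
\item $G$ does not have property (T);
\item $\mu_m$ is bijective for all separable coefficients, and so is $\mu_r$ if $G$ has Yu's property A.
\end{enumerate}
\end{thm}

\subsection*{Organization of the paper}

Section \ref{sec-notation} fixes the terminology. In Section \ref{sec-walls} we define wall systems, and show that they exist under either of the two dimension assumptions. Section \ref{sec-cube} associates to a wall system a covering group and a proper action of it on a cube complex. Theorems \ref{thm-limit} and \ref{thm-T} are deduced in Section \ref{sec-approx}. Section \ref{sec-assembly} deals with assembly maps, and completes the proofs of Theorems \ref{thm-BC} and \ref{thm-hd}.

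\section{Notation and terminology} \label{sec-notation}

\subsection{Graphs and groups}

Let $G$ be a compactly generated totally disconnected locally compact group. A \textit{Cayley--Abels graph} of $G$ is a connected locally finite simple graph $X$ on which $G$ acts vertex-transitively with compact open stabilizers. Such a graph exists and is quasi-isometric to $G$ \cite{CH}. When $G$ is discrete we always take a Cayley graph. We identify $X$ with its vertex set, and write $\dist$ for the distance and $\ball(x,\rho)$ for closed balls. For $R \geq 1$, let $X^{(R)}$ be the complex obtained from $X$ by gluing a disc along every closed path of length at most $R$.

A metric space has \textit{asymptotic dimension at most one} if for every $r$ it is covered by two families of uniformly bounded subsets, such that distinct members of the same family are at distance greater than $r$. A countable group is endowed with any proper left-invariant metric. Asymptotic dimension does not increase when passing to a subgroup.

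A continuous isometric action is \textit{proper} if the elements moving a given point by at most a given distance form a relatively compact set.

\subsection{Cochains}

A \textit{cochain} is a function $w$ from the oriented edges of $X$ to $\Q$ such that $w(y,x) = -w(x,y)$. Its \textit{carrier} $[w]$ is the set of endpoints of the edges on which $w$ does not vanish. The group $G$ acts on cochains by $(gw)(gx,gy) = w(x,y)$. For a function $f : X \to \Q$ we put $df(x,y) = f(y)-f(x)$. For $F \subset X$ we write $\one_F$ for the indicator function and $\partial F$ for the carrier of $d\one_F$. Note that
\begin{equation} \label{eq-boundary}
\text{if exactly one of $x,y$ lies in $F$, then } \dist(x,\partial F) \leq \dist(x,y).
\end{equation}

\subsection{Right-angled Artin groups} \label{subsec-raag}

We recall some standard facts, see for instance \cite{Cha,HW}. Given a simple graph with vertex set $W$, the right-angled Artin group $A$ has generators $t_w$, $w \in W$, and relations $[t_w,t_{w'}]=1$ for adjacent $w,w'$. We write $|a|$ for the word length of $a \in A$, and $\st(w)$ for the set formed by $w$ and its neighbours.

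For $S \subset W$, let $A_S$ be the subgroup generated by the $t_w$, $w \in S$. Every $a \in A$ has a \textit{support} $\supp(a)$, which is the smallest $S$ such that $a \in A_S$. It has at most $|a|$ elements.

The Cayley graph of $A$ is the $1$-skeleton of a CAT(0) cube complex $\Sigma$, in which the edge from $b$ to $bt_w$ is \textit{labelled} $w$. Two edges dual to the same hyperplane have the same label $w$, and if $b$ is an endpoint of the first and $b'$ an endpoint of the second, then
\begin{equation} \label{eq-hyperplane}
b^{-1}b' \in A_{\st(w)}.
\end{equation}
The \textit{convex hull} of a set $\Omega$ of vertices is the smallest convex subcomplex of $\Sigma$ containing $\Omega$. It is a CAT(0) cube complex. Since half-spaces are convex, every hyperplane dual to one of its edges separates two points of $\Omega$.

Finally, the combinatorial distance on a CAT(0) cube complex is conditionally of negative type \cite{NR}. Hence a group acting properly on such a complex has the Haagerup property, and every continuous action of a group with property (T) has bounded orbits.

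\section{Wall systems} \label{sec-walls}

\begin{center}
\textit{In Sections \ref{sec-walls} to \ref{sec-approx}, $G$ is a non-compact, compactly generated, totally disconnected locally compact group, $X$ is a Cayley--Abels graph of $G$, and $x_0$ is a base vertex.}
\end{center}

\subsection{Definitions}

Let $r \geq 1$ be an integer. An \textit{$r$-cocycle} is a non-zero integer valued cochain with finite carrier, whose sum along every closed path of length at most $r$ is zero. For example $d\one_{\{x\}}$ is an $r$-cocycle for every $r$. The sum of an $r$-cocycle along a longer closed path need not vanish.

\begin{defi} \label{def-walls}
A \textit{wall system at scale $r$} is a $G$-invariant set $W$ of $r$-cocycles, consisting of finitely many $G$-orbits, for which there is an integer $D$ with the following property. For every finite $F \subset X$, the cochain $d\one_F$ is a finite linear combination, with rational coefficients, of elements of $W$ whose carriers lie in the $D$-neighbourhood of $\partial F$.
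\end{defi}

As there are finitely many orbits, we may and will choose $D$ so that all carriers have diameter at most $D$. For the same reason the elements of $W$ take uniformly bounded values. Since $X$ has bounded degree, it follows that
\begin{equation} \label{eq-locfin}
\sup_{x \in X} \, \# \{ w \in W : [w] \cap \ball(x,\rho) \neq \emptyset \} < \infty \quad \text{for every } \rho.
\end{equation}

\subsection{Existence}

\begin{prop} \label{prop-asdim}
If $X$ has asymptotic dimension one, then there is a wall system at every scale.
\end{prop}

\begin{proof}
Fix $r \geq 1$. Let $\mathcal{U}$ and $\mathcal{V}$ be two families of sets of diameter at most $D_0$ which together cover $X$, distinct members of the same family being at distance greater than $r$. After removing $\bigcup \mathcal{U}$ from the members of $\mathcal{V}$ and discarding empty sets, the two families form a partition of $X$. An edge joining two different parts joins a member of $\mathcal{U}$ to a member of $\mathcal{V}$.

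For $U \in \mathcal{U}$ and $V \in \mathcal{V}$, let $w_{U,V}$ be the cochain equal to $1$ on the edges from $U$ to $V$, to $-1$ on their opposites, and to $0$ elsewhere. Consider a closed path of length at most $r$. If it meets both $U$ and $V$, then it is contained in $U \cup V$, and $w_{U,V}$ agrees with $d\one_V$ on its edges. Otherwise $w_{U,V}$ vanishes on its edges. So $w_{U,V}$ is an $r$-cocycle whenever it is non-zero, and in that case $U \cup V$ has diameter at most $2D_0+1$.

Let $D = 2D_0+2$, and let $W$ be the set of all $r$-cocycles with values in $\{0,\pm 1\}$ and carrier of diameter at most $D$. This set is $G$-invariant with finitely many orbits. It contains the non-zero $w_{U,V}$ and all the $d\one_{\{x\}}$.

Given a finite set $F$, let $F'$ be the union of the parts meeting $F$. For a part $P$, put $\epsilon(P)=1$ if $P \subset F'$ and $\epsilon(P) = 0$ otherwise. Then
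\[ d\one_F = d\one_{F'} - \sum_{x \in F' \setminus F} d\one_{\{x\}} = \sum_{U,V} \big(\epsilon(V)-\epsilon(U)\big) w_{U,V} - \sum_{x \in F' \setminus F} d\one_{\{x\}}, \]
and only finitely many terms are non-zero. If the term indexed by $(U,V)$ is non-zero, then $U \cup V$ meets both $F$ and its complement, so it lies within distance $2D_0+1$ of $\partial F$ by \eqref{eq-boundary}. Similarly every $x \in F' \setminus F$ is within distance $D_0$ of $\partial F$. So all the carriers involved lie in the $D$-neighbourhood of $\partial F$.
\end{proof}

\begin{prop} \label{prop-hd}
If $G$ is discrete and $\hd_\Q(G) \leq 1$, then there is a wall system at every scale.
\end{prop}

\begin{proof}
Let $C_1$ be the $\Q G$-module of rational $1$-chains of the Cayley graph $X$. The boundary map $\partial_1$ sends $C_1$ onto the augmentation ideal $I$ of $\Q G$, and the assumption means that $I$ is flat. Let $Z \subset \ker \partial_1$ be the submodule generated by the closed paths of length at most $r$. There are finitely many orbits of edges and of such paths, and edge stabilizers are finite, so $C_1/Z$ is a finitely presented module.

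A morphism from a finitely presented module to a flat module factors through a finitely generated free module \cite{Laz}. We apply this to $C_1/Z \to I$, and lift to $C_1$ the resulting morphism from a free module to $I$. This yields a $G$-equivariant linear map $T : C_1 \to C_1$ such that
\[ T(Z) = 0 \quad \text{and} \quad \partial_1 T = \partial_1. \]
By equivariance there are integers $N,D \geq 1$ such that for every oriented edge $e'$, the chain $N\,T(e')$ is integral, and all its vertices are within distance $D$ of both endpoints of $e'$.

For oriented edges $e,e'$, let $w_e(e')$ be the coefficient of $e$ in $N\,T(e')$. Then $w_e$ is zero or an $r$-cocycle, its carrier lies within distance $D$ of $e$, and $gw_e = w_{ge}$. For a finite set $F$, the identity $\partial_1 T = \partial_1$ shows that $d\one_F$ takes the same value on $e'$ and on $T(e')$. This reads
\[ d\one_F = \frac{1}{N} \sum_e w_e, \]
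where $e$ ranges over the edges going from $X \setminus F$ to $F$. Hence the non-zero $w_e$ form a wall system at scale $r$.
\end{proof}

\section{Cubulating a covering group} \label{sec-cube}

In this section we fix a wall system $W$ at scale $r$, with its constant $D$.

\subsection{Labels of paths}

Declare two distinct elements of $W$ adjacent if their carriers are at distance at most $r$. Let $A$ and $\Sigma$ be the corresponding right-angled Artin group and cube complex. By \eqref{eq-locfin} there is $\Delta$ such that every $\st(w)$ has at most $\Delta$ elements. The group $G$ acts on $A$ by the automorphisms $g(t_w) = t_{gw}$, with open stabilizers. Giving $A$ the discrete topology, we obtain a totally disconnected locally compact group $A \rtimes G$, which acts continuously on $\Sigma$ by $(a,g) \cdot b = a\,g(b)$.

The \textit{label} of an oriented edge $e$ of $X$ is
\[ \ell(e) = \prod_{w \in W} t_w^{\,w(e)} \in A. \]
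The non-trivial factors are finite in number, and they commute because the corresponding carriers contain the endpoints of $e$. The opposite edge has label $\ell(e)^{-1}$, we have $\ell(ge) = g(\ell(e))$, and $|\ell(e)|$ is bounded by some constant $M$. The label $\ell(\gamma)$ of a path $\gamma$ is the product of the labels of its successive edges. Reading crossings in a right-angled Artin group is a familiar device for surfaces and cube complexes, due to Crisp--Wiest \cite{CW} and Haglund--Wise \cite{HW}.

\begin{lem} \label{lem-short}
Every closed path of length at most $r$ has trivial label.
\end{lem}

\begin{proof}
All the generators occurring in the label correspond to carriers meeting the path, so they commute pairwise. The total exponent of $t_w$ is the sum of $w$ along the path, which is zero.
\end{proof}

The next result is the heart of the paper. For $n \geq 0$ we put
\[ K(n) = n(3D+2r+3). \]

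\begin{prop} \label{prop-key}
Let $\gamma$ be a path from $x$ to $y$, of any length, such that $\supp(\ell(\gamma))$ has at most $n$ elements. Then the ball $\ball(x,K(n))$ contains $y$, as well as the carrier of every element of $\supp(\ell(\gamma))$.
\end{prop}

\begin{proof}
Write $a = \ell(\gamma)$ and $S = \supp(a)$. We first find a sphere around $x$ which is far from $S$. Call an integer $\rho$ \textit{bad} for $w \in S$ if $|\dist(x,z) - \rho| \leq D+r+1$ for some $z \in [w]$. As $[w]$ has diameter at most $D$, at most $3D+2r+3$ integers are bad for $w$. So we may choose $\rho \in \{0,\ldots,K(n)\}$ which is bad for no element of $S$.

Let $F = \ball(x,\rho)$. The points of $\partial F$ are at distance $\rho$ or $\rho+1$ from $x$. Hence for $w \in S$, the carrier $[w]$ is at distance greater than $D+r$ from $\partial F$, and by \eqref{eq-boundary} it is either contained in $F$ or disjoint from $F$. Let $S = S_{\mathrm{in}} \sqcup S_{\mathrm{out}}$ be the corresponding partition. It is enough to prove that $y \in F$ and that $S_{\mathrm{out}}$ is empty.

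By Definition \ref{def-walls} we can write
\[ d\one_F = \sum_{w \in S'} q_w w, \]
where $q_w \in \Q$ and the carriers of the elements of $S' \subset W$ lie within distance $D$ of $\partial F$. Then $S$ and $S'$ are disjoint, and no element of $S$ is adjacent to an element of $S'$. Let $Q = \{m^q : q \in \Q\}$ be a copy of the additive group $\Q$, written multiplicatively. We may therefore define a morphism to the free product
\[ \varphi : A \to A_S * Q, \qquad \varphi(t_w) = \begin{cases} t_w & \text{if } w \in S, \\ m^{q_w} & \text{if } w \in S', \\ 1 & \text{otherwise.} \end{cases} \]
Put $f = \one_F - 1$, and let $H$ be the subgroup generated by $A_{S_{\mathrm{in}}}$ and $m^{-1}A_{S_{\mathrm{out}}}m$. We claim that for every oriented edge $(u,v)$,
\begin{equation} \label{eq-claim}
m^{f(u)} \, \varphi(\ell(u,v)) \, m^{-f(v)} \in H.
\end{equation}
Assume first that all the elements of $S$ vanish on $(u,v)$. Then $\varphi(\ell(u,v)) = m^{d\one_F(u,v)} = m^{f(v)-f(u)}$, and the element in \eqref{eq-claim} is trivial. Assume now that some $w \in S$ does not vanish on $(u,v)$. Then $u,v \in [w]$, so all the elements of $S'$ vanish on $(u,v)$, and $u,v$ are on the same side of $F$. If they are in $F$, then $f(u)=f(v)=0$ and $\varphi(\ell(u,v)) \in A_{S_{\mathrm{in}}}$. If not, then $f(u)=f(v)=-1$ and $\varphi(\ell(u,v)) \in A_{S_{\mathrm{out}}}$. This proves the claim.

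We multiply the elements \eqref{eq-claim} along $\gamma$. Since $f(x)=0$ and $\varphi(a)=a$, we get $a\,m^{-f(y)} \in H$. The projection $A_S * Q \to Q$ kills both $a$ and $H$, so $f(y)=0$. Thus $y \in F$ and $a \in H$.

Finally, the subgroup generated by $A_S$ and $m^{-1}A_Sm$ is their free product. Its retraction onto $A_S$ which kills the second factor fixes $a$ and maps $H$ to $A_{S_{\mathrm{in}}}$. Hence $a \in A_{S_{\mathrm{in}}}$, and $S_{\mathrm{out}}$ is empty by definition of the support.
\end{proof}

\subsection{The covering group}

Consider the graph with vertex set $X \times A$, in which $(x,a)$ is joined to $(y,a\,\ell(x,y))$ for every edge $(x,y)$ of $X$. The group $A \rtimes G$ acts on this graph by $(a,g)\cdot(x,b) = (gx,a\,g(b))$. Let $\tX$ be the connected component of $(x_0,1)$. If $(y,a)$ and $(y',a')$ are vertices of $\tX$, then $a^{-1}a'$ is the label of a path from $y$ to $y'$. The stabilizer of $\tX$ in $A \rtimes G$ is
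\[ \tG = \{ (\ell(\gamma),g) : g \in G, \ \gamma \text{ a path from $x_0$ to $gx_0$} \}. \]
It contains $\{1\} \times G_{x_0}$, so it is open, and it surjects onto $G$. We call $\tG$ the \textit{covering group} associated with $W$.

Let $\Omega \subset A$ be the $\tG$-orbit of the vertex $1$ of $\Sigma$, that is, the projection of $\tX$ to $A$. Let $C$ be the convex hull of $\Omega$. It is a $\tG$-invariant CAT(0) cube complex.

We say that a vertex $b$ of $C$ \textit{lies over} $y \in X$ if there is a vertex $(y,a)$ of $\tX$ such that $\supp(a^{-1}b)$ has at most $\Delta$ elements.

\begin{lem} \label{lem-over}
The following hold:
\begin{enumerate}[label=(\alph*)]
\item an endpoint of an edge of $C$ labelled $w$ lies over some point of $[w]$;
\item every vertex of $C$ lies over some point of $X$;
\item if $b$ lies over $y$ and $b'$ lies over $y'$, then $\dist(y,y') \leq K(2\Delta + |b^{-1}b'|)$.
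\end{enumerate}
\end{lem}

\begin{proof}
$(a)$. Let $b$ be the endpoint, and $\mathfrak{h}$ the hyperplane dual to the edge. It separates two points of $\Omega$. As $\tX$ is connected, there are a vertex $(y,a)$ of $\tX$ and an edge $(y,z)$ of $X$ such that $\mathfrak{h}$ separates $a$ from $a\,\ell(y,z)$. The word defining $\ell(y,z)$ spells a path in $\Sigma$ between these two vertices, and this path contains an edge dual to $\mathfrak{h}$. Therefore $w(y,z) \neq 0$. So $y \in [w]$, and all the labels along this path belong to $\st(w)$. Together with \eqref{eq-hyperplane}, this gives $a^{-1}b \in A_{\st(w)}$. Hence $b$ lies over $y$.

$(b)$. This is clear for the points of $\Omega$. Any other vertex belongs to an edge of $C$, because $C$ is connected, and $(a)$ applies.

$(c)$. Let $(y,a)$ and $(y',a')$ be as in the definition. The element $a^{-1}a' = (a^{-1}b)(b^{-1}b')(b'^{-1}a')$ is the label of a path from $y$ to $y'$, and its support has at most $2\Delta+|b^{-1}b'|$ elements. We conclude by Proposition \ref{prop-key}.
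\end{proof}

\begin{thm} \label{thm-cube}
The CAT(0) cube complex $C$ has bounded degree, and $\tG$ acts properly on it.
\end{thm}

\begin{proof}
Let $b$ be a vertex of $C$, lying over $y$. By Lemma \ref{lem-over}, if an edge of $C$ at $b$ is labelled $w$, then $[w]$ meets $\ball(y,K(2\Delta))$. By \eqref{eq-locfin} the number of such $w$ is bounded independently of $b$. At most two edges at $b$ have a given label, so $C$ has bounded degree.

Now let $(a,g) \in \tG$ move the vertex $1$ by a combinatorial distance at most $n$, that is, $|a| \leq n$. Since $a$ is the label of a path from $x_0$ to $gx_0$, Proposition \ref{prop-key} shows that $gx_0 \in \ball(x_0,K(n))$. So $g$ lies in a fixed compact set. The same proposition shows that $a \in A_{W_n}$, where $W_n$ is the finite set of elements of $W$ with carrier in $\ball(x_0,K(n))$. The retraction of $A$ onto $A_{W_n}$ does not increase word length, so $a$ is a word of length at most $n$ in finitely many given generators. Hence there are finitely many possibilities for $a$, and the action is proper.
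\end{proof}

\subsection{Loops with trivial label}

The following is a partial converse to Lemma \ref{lem-short}.

\begin{prop} \label{prop-fill}
There is $R$ such that every closed path at $x_0$ with trivial label is null-homotopic in $X^{(R)}$.
\end{prop}

\begin{proof}
For every vertex $b$ of $C$, choose $\psi(b) \in X$ over which $b$ lies, and let $L = K(2\Delta+1)$. By Lemma \ref{lem-over}, adjacent vertices have images at distance at most $L$. So we can extend $\psi$ by sending each edge of $C$ to a path of length at most $L$. The boundary of a square is sent to a closed path of length at most $4L$. Since $C$ is simply connected, $\psi$ sends every closed edge path of $C$ to a path that is null-homotopic in $X^{(4L)}$.

Let $\gamma = (y_0,\ldots,y_k)$ be a closed path at $x_0$ with trivial label, and let $a_i \in \Omega$ be the label of $(y_0,\ldots,y_i)$, so that $a_0=a_k=1$. Join $a_i$ to $a_{i+1}$ by a combinatorial geodesic $\beta_i$. It has length at most $M$, and lies in $C$ by convexity. The concatenation $\beta$ of the $\beta_i$ is a closed path.

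The vertex $a_i$ lies over both $y_i$ and $\psi(a_i)$, so there is a path $\alpha_i$ of length at most $L$ from $y_i$ to $\psi(a_i)$. We take $\alpha_k=\alpha_0$. The edge $(y_i,y_{i+1})$ and the paths $\alpha_{i+1}$, $\psi(\beta_i)^{-1}$, $\alpha_i^{-1}$ form a closed path of length at most $1+(M+2)L$. For $R = 1+(M+4)L$, it follows that $\gamma$ is freely homotopic in $X^{(R)}$ to $\psi(\beta)$, which is null-homotopic.
\end{proof}

\section{Approximation and property (T)} \label{sec-approx}

\subsection{Direct limits}

In view of Propositions \ref{prop-asdim} and \ref{prop-hd}, the next result proves Theorem \ref{thm-limit} and Theorem \ref{thm-hd}(a).

\begin{prop} \label{prop-limit}
Assume that $G$ is discrete and that there is a wall system at every scale. Then $G$ is the direct limit of a sequence of surjections of finitely generated groups, each of which acts properly on a CAT(0) cube complex of bounded degree.
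\end{prop}

\begin{proof}
Let $X$ be the Cayley graph for a finite generating set not containing the identity, and $x_0=1$. Write $G = \mathbb{F}/N$, where $\mathbb{F}$ is free on this set, and let $N_r$ be the normal closure in $\mathbb{F}$ of the elements of $N$ of length at most $r$. A word $u$ defines a path $\gamma_u$ from $1$ to its image $\bar{u} \in G$. For $R \geq 2$, the map $u \mapsto \gamma_u$ identifies $N/N_R$ with $\pi_1(X^{(R)})$.

Let $\tG$ be the covering group of a wall system at scale $r$. By equivariance of labels, $u \mapsto (\ell(\gamma_u),\bar{u})$ is a morphism $\mathbb{F} \to \tG$. It is onto, because every path starting at $1$ is of the form $\gamma_u$. Let $N'_r$ be its kernel. By Lemma \ref{lem-short} and Proposition \ref{prop-fill}, there is $R(r) > r$ such that
\[ N_r \leq N'_r \leq N_{R(r)}. \]
Put $r_1=1$ and $r_{n+1}=R(r_n)$. Then the subgroups $N'_{r_n}$ form an increasing sequence with union $N$. So $G$ is the direct limit of the groups $G_n = \mathbb{F}/N'_{r_n}$, to which Theorem \ref{thm-cube} applies.
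\end{proof}

\subsection{Compactly presented covers}

A locally compact group is \textit{compactly presented} if, as an abstract group, it has a presentation with a compact set of generators and with relators of bounded length. It then has such a presentation on every compact generating set \cite[Chapter 8]{CH}.

\begin{prop} \label{prop-cover}
Assume that there is a wall system at every scale. Let $H$ be a compactly presented locally compact group and $\pi : H \to G$ a continuous surjective morphism. Then $H$ acts continuously and with unbounded orbits on a CAT(0) cube complex of bounded degree.
\end{prop}

\begin{proof}
Let $S$ be a compact symmetric neighbourhood of the identity generating $H$, and let $k$ be such that $H$ is presented on $S$ by relators of length at most $k$. For $x \in X$, choose a geodesic $\gamma_x$ from $x_0$ to $x$. For $s \in S$, the path $\gamma_{\pi(s)x_0}$ has length bounded by some $j \geq 1$.

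Let $\tG$ be the covering group of a wall system at scale $r \geq jk$, and put
\[ \widetilde{\pi}(s) = (\ell(\gamma_{\pi(s)x_0}),\pi(s)) \in \tG \qquad (s \in S). \]
A relator is sent to an element $(\ell(\gamma),1)$, where $\gamma$ is a closed path of length at most $jk$. This element is trivial by Lemma \ref{lem-short}, so $\widetilde{\pi}$ extends to a morphism $H \to \tG$ lifting $\pi$. It is continuous, being equal to $h \mapsto (1,\pi(h))$ near the identity. Its image surjects onto the non-compact group $G$, so it is not relatively compact. By Theorem \ref{thm-cube}, the orbits of $H$ in $C$ are unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-T} and Theorem \ref{thm-hd}(b)]
A locally compact group $G$ with property (T) is compactly generated, and it is a quotient of a compactly presented group $H$ with property (T). This is due to Shalom in the discrete case \cite[Theorem 6.7]{Sha} and to Fisher--Margulis in general \cite[Section 2]{FM}. Suppose that $G$ is non-compact and totally disconnected of asymptotic dimension at most one, or infinite and discrete with $\hd_\Q(G) \leq 1$. By Proposition \ref{prop-asdim} or \ref{prop-hd}, there is a wall system at every scale. Then Proposition \ref{prop-cover} contradicts property (T) for $H$.
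\end{proof}

\section{Assembly maps} \label{sec-assembly}

\subsection{Known results}

In this section groups are countable, coefficient algebras are separable, and $\otimes$ is the minimal tensor product. For a group $\Gamma$ we denote by $\lambda : C^*(\Gamma) \to C^*_r(\Gamma)$ the regular representation and by $\varepsilon : C^*(\Gamma) \to \C$ the trivial one. The map $\mu_r$ is the composite of $\mu_m$ with $K_*(B \rtimes_m \Gamma) \to K_*(B \rtimes_r \Gamma)$. The reference \cite{BEL} uses the Davis--L\"uck description of assembly, which is identified with the usual one in \cite{Kra}.

A group $\Gamma$ has \textit{property A} if for every finite $E \subset \Gamma$ and every $\eta>0$, there are a finite set $P \subset \Gamma$ and non-negative unit vectors $\zeta_h \in \ell^2(\Gamma)$, $h \in \Gamma$, such that
\begin{equation} \label{eq-A}
\zeta_h(z) = 0 \text{ unless } h \in Pz, \qquad \langle \zeta_{gh},\zeta_h \rangle \geq 1-\eta \ \text{ for all } g \in E, \ h \in \Gamma.
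\end{equation}

We will use the following results.

\begin{enumerate}[label=(K\arabic*)]
\item \label{K1} If $\Gamma$ has the Haagerup property, then $\mu_r$ and $\mu_m$ are bijective for all coefficients. Moreover $\Gamma$ is $K$-amenable: there is $\alpha \in KK(C^*_r(\Gamma),\C)$ such that $\lambda^*\alpha = [\varepsilon]$ \cite{HK,Tu}.
\item \label{K2} Let $G$ be a direct limit of groups $G_n$, with arbitrary structure maps, and let $B$ be a $G$-$C^*$-algebra. If $\mu_m$ with coefficients in $B$ is bijective for all subgroups of all the $G_n$, then it is bijective for $G$ \cite[Theorem 0.8(i)]{BEL}.
\item \label{K3} Bijectivity of $\mu_r$, and bijectivity of $\mu_m$, pass to increasing unions of groups \cite[Theorem 0.8(ii)]{BEL}.
\item \label{K4} A finitely generated group of finite asymptotic dimension has property A \cite{HR}. For a finitely generated group with property A, the map $\mu_r$ is injective for all coefficients \cite{HR,Hig}.
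\end{enumerate}

\subsection{Reduced crossed products of direct limits}

The analogue of \ref{K2} for $\mu_r$ is false \cite{BEL,HLS}, because reduced crossed products are not functorial for quotient maps. In this subsection we check that property A of the limit is enough to get around this, when the approximating groups have the Haagerup property.

The two techniques involved are not ours. Lifting operators along coverings by localizing their norm comes from the work of Gong--Wang--Yu \cite{GWY} and Willett--Yu \cite{WY}. The second lemma below is Cuntz's argument \cite{Cun}, which was extended to intermediate crossed products by Buss--Echterhoff--Willett \cite{BEW}. See also \cite{AF} for recent related work on the conjecture. We give full proofs, as we need arbitrary coefficients.

Let $G$ be the direct limit of a sequence of surjections $G_1 \to G_2 \to \cdots$, and write $\bar{g}$ for the image in $G$ of $g \in G_n$. Let $B$ be a $G$-$C^*$-algebra, on which each $G_n$ acts through $G$. We denote by $u_g$ the canonical unitaries of maximal crossed products and by $\lambda_g$ those of reduced ones. Consider the $C^*$-algebra
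\[ \E_n = \overline{\mathrm{span}} \, \{ b\lambda_{\bar{g}} \otimes u_g : b \in B, \ g \in G_n \} \subset (B \rtimes_r G) \otimes C^*(G_n). \]
The maps $C^*(G_n) \to C^*(G_{n+1})$ induce surjections $\E_n \to \E_{n+1}$, and $\id \otimes \varepsilon$ induces compatible surjections $\E_n \to B \rtimes_r G$. We also have a surjection
\[ p_n : B \rtimes_m G_n \to \E_n, \qquad bu_g \mapsto b\lambda_{\bar{g}} \otimes u_g. \]

\begin{lem} \label{lem-lim}
If $G$ has property A, then $\varinjlim \E_n \to B \rtimes_r G$ is an isomorphism.
\end{lem}

\begin{proof}
Let $E \subset G_1$ be finite, and let $x = \sum_{g \in E} b_g u_g \in B \rtimes_m G_1$. Denote by $x_n$ its image in $\E_n$ and by $\bar{x}$ its image in $B \rtimes_r G$. Such elements have dense image in the limit, so it is enough to prove that $\lim \|x_n\| \leq \|\bar{x}\|$.

Represent $B$ faithfully on a Hilbert space $\mathcal{H}$, and let $\pi_n$ be a faithful representation of $C^*(G_n)$ on $\mathcal{K}_n$. Then $\E_n$ acts faithfully on $\ell^2(G;\mathcal{H} \otimes \mathcal{K}_n)$, and
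\[ (x_n\xi)(h) = \sum_{g \in E} \big( h^{-1}(b_g) \otimes \pi_n(g) \big) \, \xi(\bar{g}^{-1}h). \]
Given $\eta>0$, choose $P$ and $(\zeta_h)$ as in \eqref{eq-A} for the image of $E$ in $G$. For $z \in G$, let $\phi_z$ be the operator of multiplication by $h \mapsto \zeta_h(z)$, and let $\Pi_z$ be the projection onto the functions supported in $Pz$. We have $\sum_z \phi_z^2 = 1$ and $\phi_z = \Pi_z\phi_z$. The operator $x_n' = \sum_z \phi_z x_n \phi_z$ is obtained from $x_n$ by multiplying its $(h,k)$ entry by $\langle \zeta_h,\zeta_k \rangle$. It is also the compression of $\bigoplus_z \Pi_z x_n \Pi_z$ by the isometry $\xi \mapsto (\phi_z\xi)_z$. Therefore
\[ \|x_n - x'_n\| \leq \eta \sum_{g \in E} \|b_g\| \quad \text{and} \quad \|x'_n\| \leq \sup_z \|\Pi_z x_n \Pi_z\|. \]

Choose a lift $\sigma(s) \in G_1$ of each $s \in P$. There are finitely many triples $(g,s,s') \in E \times P \times P$ with $\bar{g}s=s'$. So for $n$ large enough, the equality $g\sigma(s) = \sigma(s')$ holds in $G_n$ for all of them. Let $U_z$ be the unitary on the range of $\Pi_z$ acting by $1 \otimes \pi_n(\sigma(s))$ at the point $sz$. For such $n$ and all $z$ we have
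\[ U_z^* \, \Pi_z x_n \Pi_z \, U_z = \Pi_z (\bar{x} \otimes 1) \Pi_z. \]
Hence $\|x_n\| \leq \|\bar{x}\| + \eta \sum_g \|b_g\|$ for $n$ large enough. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lem} \label{lem-onto}
If $G_n$ is $K$-amenable, then $p_n$ is surjective in $K$-theory.
\end{lem}

\begin{proof}
Write $\Gamma = G_n$, $\E = \E_n$, $p=p_n$ and $\mathcal{M} = B \rtimes_m \Gamma$. The diagonal morphism $C^*(\Gamma) \to C^*(\Gamma) \otimes C^*(\Gamma)$ induces a morphism
\[ \delta : \E \to \E \otimes C^*(\Gamma), \qquad p(bu_g) \mapsto p(bu_g) \otimes u_g. \]
By Fell's absorption principle, both $(\id \otimes \lambda)(\E)$ and the closed span of the elements $bu_g \otimes \lambda_g$ in $\mathcal{M} \otimes C^*_r(\Gamma)$ are canonically isomorphic to $B \rtimes_r \Gamma$. So there is also a morphism
\[ \theta : \E \to \mathcal{M} \otimes C^*_r(\Gamma), \qquad p(bu_g) \mapsto bu_g \otimes \lambda_g. \]
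These morphisms satisfy $(p \otimes \id)\theta = (\id \otimes \lambda)\delta$ and $(\id \otimes \varepsilon)\delta = \id$.

Let $\alpha$ be as in \ref{K1}. For every separable $C^*$-algebra $\mathcal{A}$, the class $1_{\mathcal{A}} \otimes \alpha$ induces a map $\alpha_{\mathcal{A}} : K_*(\mathcal{A} \otimes C^*_r(\Gamma)) \to K_*(\mathcal{A})$, which is natural in $\mathcal{A}$. We obtain
\[ p_* \, \alpha_{\mathcal{M}} \, \theta_* = \alpha_{\E} \, (p \otimes \id)_* \, \theta_* = \alpha_{\E} \, (\id \otimes \lambda)_* \, \delta_* = (\id \otimes \varepsilon)_* \, \delta_* = \id, \]
so $p_*$ has a right inverse.
\end{proof}

\begin{prop} \label{prop-BC}
Let $G$ be the direct limit of a sequence of surjections of finitely generated groups with the Haagerup property. Then $\mu_m$ is bijective for all coefficients. If $G$ has property A, then so is $\mu_r$.
\end{prop}

\begin{proof}
The Haagerup property passes to subgroups, so the first assertion follows from \ref{K1} and \ref{K2}.

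Assume that $G$ has property A. By Lemma \ref{lem-lim} and continuity of $K$-theory, every class in $K_*(B \rtimes_r G)$ comes from some $K_*(\E_n)$. By \ref{K1} and Lemma \ref{lem-onto}, it then comes from $K_*(B \rtimes_m G_n)$. The morphism $B \rtimes_m G_n \to B \rtimes_r G$ factors through $B \rtimes_m G$, so $K_*(B \rtimes_m G) \to K_*(B \rtimes_r G)$ is surjective. Since $\mu_m$ is surjective, so is $\mu_r$. Finally $\mu_r$ is injective by \ref{K4}.
\end{proof}

\subsection{Proofs of the results}

\begin{proof}[Proof of Theorem \ref{thm-BC}]
The group $G$ is an increasing union of finitely generated subgroups, each of asymptotic dimension at most one. By \ref{K3} we may assume that $G$ is finitely generated, and by \ref{K1} that it is infinite. By Theorem \ref{thm-limit}, it is then the direct limit of a sequence of surjections of finitely generated groups with the Haagerup property. It has property A by \ref{K4}, so Proposition \ref{prop-BC} applies.
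\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hd}(c)]
This follows from Theorem \ref{thm-hd}(a) and Proposition \ref{prop-BC}.
\end{proof}

\subsection{Final remarks} \label{subsec-final}

The group $G$ need not inherit the properties of the groups $G_n$ of Theorem \ref{thm-limit}. Let $\mathbb{F}$ be a finitely generated free group with an infinite Kazhdan quotient $\Lambda$. The permutational wreath product $\big(\bigoplus_{\Lambda} \mathbb{Z}/2\big) \rtimes \mathbb{F}$ is finitely generated and (locally finite)-by-free, hence of asymptotic dimension one \cite{DS}. It does not have the Haagerup property \cite{CI}, so it has no proper action on a CAT(0) cube complex. There are also finitely generated simple groups of asymptotic dimension one which act properly on a CAT(0) cube complex, but on no finite dimensional one \cite{LB}.

Finally let $\Gamma$ be a cocompact lattice in $\mathrm{SL}_3(\Q_p)$. It is finitely presented, has property (T), and has asymptotic dimension two \cite{DySc}. A sequence of surjections of finitely generated groups with limit $\Gamma$ is eventually constant, so the conclusion of Theorem \ref{thm-limit} fails for $\Gamma$. Moreover the Kazhdan projection gives a non-zero class in the kernel of $K_0(C^*(\Gamma)) \to K_0(C^*_r(\Gamma))$. As $\mu_r$ is injective, this class is not in the image of $\mu_m$. So an extension of the reduced statement of Theorem \ref{thm-BC} to dimension two would require a different method.

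\end{document}
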